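\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bs}{\mathbb S}
\newcommand{\ba}{\mathbb A}
\newcommand{\X}{\mathcal X}
\newcommand{\co}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bH}{\mathbf H}
\newcommand{\N}{\mathrm N}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Reg}{\mathrm{Reg}}
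\newcommand{\s}{\mathrm{Spec}}

\title{Supersingular abelian varieties and Zeta-values of number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $2$-primary part of the special value conjecture of Flach and Morin for the ring of integers of an arbitrary number field $F$, at every integer. Equivalently, the Bloch--Kato conjecture for $\zeta_F(s)$ at negative integers holds at the prime $2$, the prime left aside in Lichtenbaum's formula. The proof also gives the $p$-primary part whenever $F$ contains the $p$-th roots of unity, and one divisibility at every prime if $F$ is totally imaginary of degree at least $6$. We extend the fundamental class of the locally symmetric space of $GL_n(\co_F)$ to a Kolyvagin system. We then evaluate this system using the polylogarithm of a supersingular abelian variety, equivariantly for its partial Frobenii. This yields a cyclotomic main conjecture for Borel's classes in $K$-theory, including the $\mu$-invariant.
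\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field and let $\X=\s(\co_F)$. For any $n\in\bz$, Weil-\'etale cohomology \cite{FM18} and derived de Rham cohomology relative to the sphere spectrum \cite{Mo} provide an invertible $\bz$-module
$$\Delta(\X/\bs,n)={\det}_\bz R\Gamma_{W,c}(\X,\bz(n))\otimes_\bz{\det}_\bz R\Gamma(\X,L\Omega^{<n}_{\X/\bs})$$
and a trivialization $\lambda:\br\simeq\Delta(\X/\bs,n)\otimes\br$. Flach and Morin conjecture \cite[Conjecture 1.9]{Mo} that
\begin{equation}\label{conj}
\lambda(\zeta_F^*(n)^{-1}\cdot\bz)=\Delta(\X/\bs,n).
\end{equation}
By Borel's theorem \cite{Bo77} the two sides differ by a rational factor. We say that the $p$-part of (\ref{conj}) holds if this factor is prime to $p$. The statements at $n$ and $1-n$ are equivalent prime by prime, by \cite[Theorem 1.8]{Mo} and \cite{FM21}. For $n=0,1$ they amount to the analytic class number formula.

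Let $n\geq2$. The statement at $1-n$ is equivalent to the Tamagawa number conjecture \cite{BK} for the motive $h^0(\s(F))(1-n)$, see \cite[Theorem 5.27]{FM18}. It is Lichtenbaum's conjecture \cite{Li} with the power of $2$ made precise. We denote by $\rho(F,n)\in\bq_{>0}$ the quotient of $|\zeta_F^*(1-n)|$ by its predicted value. If $F$ is totally imaginary, then
\begin{equation}\label{rho}
|\zeta_F^*(1-n)|=\rho(F,n)\cdot\frac{h_nR_n}{w_n},\qquad h_n=|K_{2n-2}(\co_F)|,\quad w_n=|K_{2n-1}(\co_F)_{\rm tors}|.
\end{equation}
Here $R_n$ is the Beilinson regulator of $H^1(\X,\bz(n))$, a complex place being counted twice as in Dirichlet's regulator.

One has $\rho(F,n)=1$ if $F/\bq$ is abelian. This is due to Huber--Kings \cite{HK03} and Burns--Greither \cite{BG} at odd primes, and to Flach \cite{Fl} at $2$. If $F$ is totally real and $n$ is even, the odd part follows from Wiles' theorem \cite{Wi}; for the $2$-part see the recent preprint \cite{Ch}. Abelian extensions of imaginary quadratic fields are treated at suitable split primes in \cite{JL}. In all these cases, either the regulator is trivial or an Euler system of special units is available. The purpose of this paper is to dispense with both assumptions.

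\subsection{Zeta-values at the prime $2$}

\begin{thm}\label{main} (cf. Section \ref{sect-end}).
The $2$-part of (\ref{conj}) holds for every number field $F$ and every $n\in\bz$. More generally, the $p$-part of (\ref{conj}) holds for every $n\in\bz$ whenever $F$ contains the $p$-th roots of unity.
\end{thm}

Artin's induction theorem then gives the following

\begin{cor}
The $2$-part of the Tamagawa number conjecture holds for $M(1-n)$, for every Artin motive $M$ with rational coefficients and every $n\geq2$.
\end{cor}

At the remaining primes our method gives only one inequality.

\begin{thm}\label{divisibility} (cf. Section \ref{sect-end}).
If $F$ is totally imaginary of degree at least $6$ and $n\geq2$, then $\rho(F,n)$ is an odd integer.
\end{thm}

\subsection{Borel's classes and the main conjecture}

Let $F$ be totally imaginary of degree $2r\geq6$. Following Borel, we compare the fundamental classes of the locally symmetric spaces of $GL_n$ and $GL_{n-1}$ over $F$. This gives a nonzero class
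$$z_n\in{\bigwedge}^rH^1(\X,\bq(n)),$$
see Section \ref{sect-Borel}. Let $p$ be a prime and let $G_F$ act on $\Lambda=\bz_p[[\bz_p^\times]]$ through the cyclotomic character. A basis $\epsilon$ of $\det_\Lambda^{-1}R\Gamma(\co_F[1/p],\Lambda)$ specializes, for each $n\geq2$, to an element $\epsilon(n)\in\bigwedge^rH^1(\co_F[1/p],\bq_p(n))$.

\begin{thm}\label{IMC} (cf. Section \ref{sect-IMC}).
There is an element $f$ of the normalization of $\Lambda$ such that
$$\prod_{\fp\mid p}(1-\N\fp^{n-1})\cdot z_n=\pm f(n)\,\epsilon(n)\qquad\textrm{for all }n\geq2.$$
If $F$ contains the $p$-th roots of unity, in particular if $p=2$, then $f$ is a unit.
\end{thm}

The proof has three parts. In Section \ref{sect-fund} we extend $z_n$ to a Kolyvagin system. This is done for each $n$ separately and with denominators. In Section \ref{sect-Eis} we evaluate the system on the Frobenius elements above a prime $\ell$ for which $\co_F$ acts on a supersingular abelian variety of dimension $r$. The answer is integral, is an Iwasawa function of $n$, and has an explicit leading term at $n=1$. These Frobenius elements are in general too special to detect $z_n$. However, they can be made equal to inertia elements at the auxiliary primes, and so they determine the whole system. Finally, a rigidity property of Kolyvagin systems of rank at least two (Section \ref{sect-Kol}) shows that $f$ is integral and computes $f(1)$, without the Gross--Kuz'min conjecture. For $p=2$ it also gives a congruence between odd and even weights, without assuming $\mu=0$.

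Several ideas come from earlier work. The relation between fundamental classes and $K_2$ was studied for imaginary quadratic fields in \cite{CV} and \cite{BJGRY}. Our local operators are modelled on derived Hecke operators \cite{Ve}. In rank one they are the classes of Spiess \cite{Sp} and Dasgupta--Spiess \cite{DS}, whose treatment of trivial zeros we follow. The Eisenstein class is an \'etale version of Sullivan's trivialization of the Euler class \cite{Su} and of the polylogarithm of \cite{BKL}. Its constant term is computed in the spirit of \cite{HK99}, and the use of partial Frobenii is suggested by \cite{NS}. The algebra of Section \ref{sect-Kol} builds on \cite{MR04} and \cite{MR16}, and we use the ultraprimes of \cite{Sw}.

\section{Notations}

Until Section \ref{sect-end}, $F$ is totally imaginary of degree $2r$ with $r\geq3$, and $p$ is an arbitrary prime. For $n\geq2$ we use the following theorems of Borel, Soul\'e and Rost--Voevodsky, see \cite{Bo74}, \cite{So} and \cite[Chapter VI]{We}. The group $H^1(\co_F[1/p],\bz_p(n))=H^1(\X,\bz(n))\otimes\bz_p$ has rank $r$. The order of its torsion subgroup and the order of $H^2(\co_F[1/p],\bz_p(n))$ are the $p$-parts of $w_n$ and $h_n$.

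\subsection{The Iwasawa algebra}

Let $\chi:G_F\to\bz_p^\times$ be the cyclotomic character, let $F_k=F(\mu_{p^k})$, and fix a generator of $\bz_p(1)$. We write $f\mapsto f(n)$ for the homomorphism $\Lambda\to\bz_p$, $[a]\mapsto a^n$, and call it the weight $n$. The quotients of $\Lambda$ by its minimal primes are its \emph{components}. They are isomorphic to $\bz_p[[T]]$, and their product is the normalization of $\Lambda$. The weights $n\geq2$ separate the elements of $\Lambda$.

For a finite id\`ele $y$ of $F$ we set
$$\nu(y)=\N(y_p)\,|y|\in\bz_p^\times,\qquad\psi(y)=[\nu(y)]\,\nu(y)^{-1}\in\Lambda^\times.$$
These characters are trivial on $F^\times$, and $\nu$ corresponds to $\chi^{\pm1}$ by class field theory. Let $I\subset\Lambda$ be the ideal generated by the $[\chi(\gamma)]-1$. Let $J$ (resp. $J_\fp$) be the ideal generated by the $\psi(y)-1$ for all $y$ (resp. for $y\in F_\fp^\times$). We denote by $g$ the number of primes $\fp\mid p$. We choose a prime $t\nmid p$ of $F$ and set
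$$\theta=1-[\N t]^{-1},\qquad\mathcal E(n)=\prod_{\fp\mid p}(1-\N\fp^{n-1}).$$

\subsection{Passage to the limit}

Most objects below depend on an integer $k$, usually omitted from the notation. We set $R=\bz/p^k$ and $\Lambda_k=R[R^\times]$. Unless otherwise stated, coefficients are in $R$, and $\cS(-)$ denotes locally constant $R$-valued functions with compact support. We write $\ev$ for evaluation at $0$.

Fix a non-principal ultrafilter on the set of $k$. For a sequence $H=(H_k)$ of $R$-modules, let $\bH$ be its ultraproduct with $p$ inverted. This is an exact functor to $\bq_p$-vector spaces, compatible with cup products. It kills every element annihilated by a power of $p$ independent of $k$; we call such elements \emph{negligible}. By compactness, a sequence of elements of $R$ (resp. $\Lambda_k$) has a limit in $\bz_p$ (resp. $\Lambda$). We therefore view the pairing between cohomology $\bH^i$ and homology $\bH_i$ as $\bq_p$-valued. We set $\G=\prod_kG_{F_k}$.

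\subsection{Auxiliary primes}

An \emph{auxiliary prime} is a sequence $v=(v_k)$ of degree one primes of $F$, where $v_k\nmid p$ splits in $F_k$ and its residue characteristic is unramified in $F$. We choose a place of $\bar F$ above each $v_k$, Frobenius elements $\varphi_v\in\G$, and inertia elements $\tau_v\in\G$ whose tame character is the fixed generator of $\bz_p(1)$. The letter $S$ always denotes a finite set of auxiliary primes with distinct residue characteristics. We write $Sv$ for $S\cup\{v\}$.

A \emph{supersingular prime} is a sequence $\ell=(\ell_k)$ of rational primes such that $\ell_k\equiv-1$ mod $p^k$ and $\ell_k\co_F$ is a product of $r$ distinct primes $\lambda_1,\dots,\lambda_r$ of degree two. We choose Frobenius elements $\varphi_\ell=(\varphi_{\lambda_1},\dots,\varphi_{\lambda_r})\in\G^r$. We always take $\ell$, $t$ and $S$ to be pairwise coprime. Note that $\N v=\N\lambda_j=1$ in $R$.

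\subsection{Chern classes}

For a discrete group $G$ and a $G$-space $Z$, we denote by $H^*_G(Z)$ equivariant cohomology and by $H^*(G,Z)$ the equivariant cohomology of a point relative to $Z$. We use similar notation for homology with coefficients in a complex of $G$-modules.

A representation $V$ of $G$ over $F$ has \'etale Chern classes $c_i\in H^{2i}(G\times G_F,R(i))$, where we forget the topology of $G_F$. Restricting along $\bz\to G_F$, $1\mapsto\sigma$, for $\sigma\in\G$, we write
$$c_i=u_i+x_i(\sigma)\,\alpha,\qquad u_i\in H^{2i}(G),\quad x_i(\sigma)\in H^{2i-1}(G),$$
where $\alpha$ generates $H^1(\bz)$. For $G=F^\times$ and $V=F$, the class $x_1(\sigma)$ is the Kummer pairing with $\sigma$.

\begin{lem}\label{chern}
\begin{enumerate}
\item The $u_i$ are negligible for $i\geq1$. The class $x_i(\sigma)\in\bH^{2i-1}(G)$ is additive in short exact sequences and vanishes for $i>\dim V$.
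\item If $G$ preserves an $\co_F[1/pS]$-lattice and $y\in H_{2i-1}(G)$, then $\sigma\mapsto\langle x_i(\sigma),y\rangle$ is the restriction of a class in $H^1(\co_F[1/pS],R(i))$.
\end{enumerate}
\end{lem}
\begin{proof}
The class $u_i$ is a Galois invariant element of $H^{2i}(G)(i)$, hence is negligible. Additivity follows from the Whitney formula. In (2), the class $c_i$ is defined over $\co_F[1/pS]$, and we take its slant product with $y$.
\end{proof}

\section{Kolyvagin systems}\label{sect-Kol}

\subsection{Galois modules}

Let $C$ be the $\Lambda$-dual of $R\Gamma(\co_F[1/p],\Lambda)$. Since $F$ has no real place, $C$ is perfect with homological amplitude $[0,2]$. We have $H_0(C)=\Lambda/I$. The module $\fX=H_1(C)$ is the extension of scalars of the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ unramified outside $p$. Specializing at weights $n\geq2$, we see that $H_2(C)=0$ and that $\fX$ has rank $r$ on every component.

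Set $H^2=H^2(\co_F[1/p],\Lambda)$. By the Artin map, an element of $G_{F_k}$ defines a class in $\mathrm{Pic}(\co_{F_k}[1/p])$, hence in $H^2(\co_F[1/p],\Lambda_k)$. In the limit we get a homomorphism $\partial:\G\to H^2$. Class field theory gives an exact sequence
\begin{equation}\label{cft}
0\to\Lambda\cdot\partial(\G)\to H^2\to\bigoplus_{\fp\mid p}\Lambda/J_\fp\to\Lambda/J\to0.
\end{equation}

The cone of $R\Gamma(\co_F[1/p],\Lambda_k)\to R\Gamma(\co_F[1/pS],\Lambda_k)$ has cohomology $\Lambda_k^S$ in degrees $1$ and $2$. We pull this triangle back to the degree $1$ part of the cone and dualize. The result is a triangle
$$\Lambda_k^S[1]\xrightarrow{(\tau_v)}C_{S,k}\longrightarrow C\otimes^L\Lambda_k\xrightarrow{(\partial\varphi_v)}\Lambda_k^S[2],$$
and any element of $G_{F_k}$ defines a class in $H_1(C_{S,k})$. Represent $C$ by a finite complex of finite projective modules and take limits of the cocycles $\partial\varphi_v$. We obtain a perfect complex $C_S$ over $\Lambda$. The module $\fX_S=H_1(C_S)$ sits in an exact sequence
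\begin{equation}\label{XS}
0\to\bigoplus_{v\in S}\Lambda\tau_v\to\fX_S\to\fX\to0,
\end{equation}
and is generated by the image of a homomorphism $\G\to\fX_S$. A sequence of classes in $H^1(\co_F[1/pS],R(n))$ defines a map $\fX_S\to\bz_p$ which is $\Lambda$-linear for the weight $n$.

\begin{lem}\label{cheb}
\begin{enumerate}
\item Given $\sigma\in\G$ and finitely many sets $S$, there is an auxiliary prime $v$, of new residue characteristic, such that $\partial\varphi_v=\partial\sigma$ and $\varphi_v=\sigma$ in each $\fX_S$.
\item Given distinct $v_1,\dots,v_r\in S$, there is a supersingular prime such that $\varphi_{\lambda_j}=\tau_{v_j}$ in $\fX_S$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is Chebotarev's theorem, applied for each $k$. For the second, let $c$ be a complex conjugation. Choose $\gamma_1,\dots,\gamma_r\in G_\bq$ such that the $\gamma_j$ and the $\gamma_jc$ represent $G_F\backslash G_\bq$. The element $\tau=\prod_i\gamma_i^{-1}\tau_{v_i}\gamma_i$ fixes the Galois closure of $F_k$. Let $\ell_k$ have Frobenius $c\tau$ in a large finite Galois extension of $\bq$. Then $\ell$ is supersingular, and in this extension we may take $\varphi_{\lambda_j}=\gamma_j(c\tau)^2\gamma_j^{-1}$.

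This is the product of the $2r$ elements $\gamma\tau_{v_i}\gamma^{-1}$ with $\gamma=\gamma_jc\gamma_i^{-1}$ or $\gamma=\gamma_j\gamma_i^{-1}$. Such an element is an inertia element of the same residue characteristic as $v_i$. Since $v_i$ has degree one, it lies above a prime of $S$ only if $\gamma\in G_F$, that is, only for $\gamma=\gamma_j\gamma_j^{-1}$. All other factors vanish in $\fX_S$.
\end{proof}

\subsection{The determinantal system}

\begin{defn}
A Kolyvagin system with values in a $\Lambda$-module $M$ is a family of $\Lambda$-linear maps $\kappa_S:\bigwedge^r\fX_S\to M$ such that
$$\kappa_{Sv}(\tau_v,\xi_2,\dots,\xi_r)=\kappa_S(\varphi_v,\xi_2,\dots,\xi_r).$$
\end{defn}

No transversality is required, so these are weak Kolyvagin systems in the terminology of \cite{MR04}.

The basis $\epsilon$ of the introduction defines an alternating $r$-form on $\fX$ with values in the total fraction ring of $\Lambda$. By (\ref{XS}) there is a unique alternating $(|S|+r)$-form $\epsilon_S$ on $\fX_S$ with $\epsilon_S((\tau_v)_{v\in S},\xi)=\epsilon(\xi)$. We set
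$$b_S(\xi)=(-1)^{|S|}\,\theta\,\epsilon_S((\varphi_v)_{v\in S},\xi).$$
Exchanging the arguments $\varphi_v$ and $\tau_v$ shows that $b$ is a Kolyvagin system.

Fix $\fp_0\mid p$, and set $\mathfrak a=\sum_\fp J_\fp$ and $\mathfrak b=\prod_{\fp\neq\fp_0}J_\fp$. The group $\co_F[1/pS]^\times$ has rank $|S|+r+g-1$. For $\sigma\in\G^r$, evaluate the homomorphisms
$$x_1(\varphi_v)\ \ (v\in S),\qquad x_1(\sigma_j)\ \ (1\leq j\leq r),\qquad\psi|_{F_\fp^\times}-1\in J_\fp/J_\fp^2\ \ (\fp\neq\fp_0)$$
on a basis of this group modulo torsion. Let $\Reg_S(\sigma)\in\mathfrak b/\mathfrak{ab}$ be the limit of the determinants. We denote by $Cl_S$ the class group of $\co_F[1/pS]$, which is constant along the ultrafilter, and by $w$ the number of roots of unity in $F$.

\begin{lem}\label{alglead}
On the component containing the weight one, choose the variable $T$ with $T(1)=0$. There is $u\in\bz_p^\times$ such that
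$$b_S(\sigma)\equiv u\,\theta(1)\,\frac{|Cl_S|}{w}\,\Reg_S(\sigma)\pmod{T^g\bq_p[[T]]}.$$
\end{lem}
\begin{proof}
Reduce the dual of $C_S$ modulo $T$. Its cohomology is given by Kummer theory and class field theory. It vanishes in degree $0$, and in degree $1$ it is the limit of the groups $\co_F[1/pS]^\times\otimes R$. In degree $2$ its torsion subgroup is $Cl_S\otimes\bz_p$, and the invariants at the $\fp\neq\fp_0$ identify the free quotient with $\bz_p^{g-1}$. The Bockstein operator for $T$ is the cup product with the character $([\chi]\chi^{-1}-1)/T$ mod $T$. By local reciprocity, its invariant at $\fp$ is $\pm(\psi|_{F_\fp^\times}-1)/T$.

Now $\epsilon_S((\varphi_v),\sigma)$ is the determinant of the cone of $((\varphi_v),\sigma):\Lambda^{|S|+r}[1]\to C_S$. Decompose $C_S/T$ into free modules and complexes $[\bz_p\xrightarrow{d}\bz_p]$ with $d\neq0$, and expand this determinant in $T$. Up to a unit, the complexes of the second kind contribute $|Cl_S|/w$ to the coefficient of $T^{g-1}$. The free modules contribute the determinant of the map formed by $(\varphi_v)$, $\sigma$ and the Bockstein operator.
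\end{proof}

\subsection{Rigidity}\label{sect-rigid}

Let $\co$ be the localization of a component of $\Lambda$ at a prime of height one. We denote by $\varpi$ a uniformizer, by $\mathbb F$ the residue field and by $Q$ the fraction field. Each of the modules $\co/I$, $\co/J$, $\co/J_\fp$ has length $0$ or $1$, and has length $0$ if $\varpi\mid p$. We assume that $\theta\co=I\co$. This holds for a suitable $t$ by Chebotarev's theorem. It holds for every $t$ if $\varpi\mid p$, or if $\varpi$ defines the weight one.

We have $H_1(C_S\otimes\co)=\fX_S\otimes\co$, since either $\co$ is flat over $\Lambda$ or $I\co=\co$. Hence the valuation of $b_S(\xi)$ is the length of $(\fX_S\otimes\co)/\langle(\varphi_v),\xi\rangle$. Let $M$ be the torsion submodule of $\fX\otimes\co$, so that $H^2\otimes\co=\Hom(M,Q/\co)$. The torsion submodule of $\fX_S\otimes\co$ is the common kernel in $M$ of the $\partial\varphi_v$, $v\in S$. It contains the common kernel $M_0$ of all the $\partial\sigma$. By (\ref{cft}), the length of $M_0$ is
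$$m=\sum_\fp\mathrm{length}(\co/J_\fp)-\mathrm{length}(\co/J).$$

We set $\fY_S=(\fX_S\otimes\co)/M_0$, $\bar\fY_S=\fY_S/\varpi$ and $s=\dim\bar\fY_\emptyset-r$. We call $S$ \emph{minimal} if $|S|=s$ and $\bar\fY_S/\langle(\varphi_v)\rangle$ has dimension $r$. In that case $\fY_S$ is free, $\bar\fY_S=\bar\fY_\emptyset$, and $b_S$ is nonzero modulo $\varpi^{m+1}$.

\begin{prop}\label{rigid}
Minimal sets exist. Let $\kappa$ be a Kolyvagin system with values in $\varpi^m\co$, and write $\kappa_\emptyset=fb_\emptyset$ with $f\in Q$. Then $f\in\co$, and $\kappa_S\equiv fb_S$ modulo $\varpi^{m+1}$ for every minimal $S$.
\end{prop}
\begin{proof}
Divide $\kappa$ and $b$ by $\varpi^m$ and view them as $\co$-valued forms on the $\fY_S$. Let $M_S$ be the torsion submodule of $\fY_S$, and let $\mathrm{ord}(\kappa_S)$ be the least valuation of a value of $\kappa_S$.

By a \emph{test} we mean a nonzero homomorphism $\G\to\mathbb F$ induced by a $\Lambda$-linear form on some $\fX_S$ or on $H^2$. The image of a test is infinite. This is clear in characteristic zero. In characteristic $p$, conjugation by $\gamma\in G_F$ shows that the image is stable under multiplication by $[\chi(\gamma)]$, respectively by $[\chi(\gamma)]^{-1}\chi(\gamma)$, and these have infinite order for suitable $\gamma$. A group is never a finite union of subgroups of infinite index. By Lemma \ref{cheb}(1), any finite set of tests is therefore nonzero on $\varphi_v$ for some new auxiliary prime $v$.

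\textbf{(1)} Suppose $f\neq0$. Starting from $S=\emptyset$, we add one prime $v$ at a time, as long as $M_S\neq0$, subject to three tests:
\begin{itemize}
\item $\partial\varphi_v$ is nonzero on $M_S[\varpi]$;
\item $\varphi_v$ is not in the span of the previous Frobenius elements in $\bar\fY_\emptyset$;
\item $\kappa_S(\varphi_v,-)$ takes a value of valuation $\mathrm{ord}(\kappa_S)$.
\end{itemize}
If $a$ is the length of $M_S/M_{Sv}$, then $\tau_v$ is divisible by $\varpi^a$ in $\fY_{Sv}/M_{Sv}$. The Kolyvagin relation gives $\mathrm{ord}(\kappa_{Sv})\leq\mathrm{ord}(\kappa_S)-a$. The dimension of $M_S[\varpi]$ drops by one at each step, so after $s$ steps $S$ is minimal and
\begin{equation}\label{bound}
0\leq\mathrm{ord}(\kappa_S)\leq\mathrm{ord}(\kappa_\emptyset)-\mathrm{length}(M_\emptyset)=\mathrm{ord}(f).
\end{equation}
Hence $f\in\co$. Taking $\kappa=b$ shows that minimal sets exist.

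\textbf{(2)} Let $S$ be minimal and let $\bar\kappa_S$ be the form induced on $\bar\fY_\emptyset$. The $\partial\varphi_v$, $v\in S$, form a basis of the dual of $M_\emptyset[\varpi]$. Choose $v'$ such that all coordinates $a_v$ of $\partial\varphi_{v'}$ in this basis are nonzero, and such that $\varphi_{v'}$ is not in the span of the $\varphi_v$ in $\bar\fY_\emptyset$. For $v\in S$, the set $S'=Sv'-\{v\}$ is minimal, and $\tau_v+a_v\tau_{v'}=0$ in $\bar\fY_{Sv'}$. Applying $\bar\kappa_{Sv'}$ we find
\begin{equation}\label{exchange}
\bar\kappa_{S'}(\varphi_v,-)=-a_v\,\bar\kappa_S(\varphi_{v'},-).
\end{equation}
As $r\geq2$, we may insert $\varphi_v$ as second argument, and we get $\bar\kappa_S(\varphi_{v'},\varphi_v,-)=0$. This forces $\bar\kappa_S(\varphi_v,-)=0$, since otherwise we could have imposed the opposite as a further test on $v'$. Thus $\bar\kappa_S$ factors through a space of dimension $r$, and $\bar\kappa_S=c(S)\,\bar b_S$ for some $c(S)\in\mathbb F$.

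The relation (\ref{exchange}) also holds for $b$, with both sides nonzero. Hence $c(S')=c(S)$. Any two minimal sets can be transformed into a common third one by $s$ such exchanges, so $c(S)$ does not depend on $S$. Lift it to $c\in\co$. The system $\kappa-cb$ vanishes modulo $\varpi$ on every minimal set. By (\ref{bound}), $f-c$ is not a unit.
\end{proof}

\section{The fundamental classes}\label{sect-fund}

We set $\mathfrak o=\co_F\otimes\bz_{(p)}$, $V=F^n$ and $G=GL_n(\mathfrak o)$. Let $\B$ be the Tits building of $V$, which is empty for $n=1$. Since $\mathfrak o$ is principal, $G$ acts transitively on the flags of each type.

\subsection{Chern classes on the Tits building}

Let $\B_j\subseteq\B$ be the subcomplex spanned by the subspaces $W$ with $j<\dim W<n-j$.

\begin{lem}\label{boundary}
For any $\sigma\in\G$ and $j\geq0$, the class $x_{n-j}(\sigma)$ vanishes in $\bH^*_G(\B_j)$.
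\end{lem}
\begin{proof}
We may assume $\B_j\neq\emptyset$. Let $d=n-j-1$, and let $\bH$ be the $G$-equivariant cohomology of the diagram of schemes $W\mapsto\mathbb P(W)_{\bar F}$ indexed by $\B_j$. The group $\Pi=\prod_kG_F$ acts on $\bH$. In the spectral sequence of this diagram, $\Pi$ acts on the row $H^{2i}(\mathbb P(W))$ by $\chi^{-i}$, where $0\leq i<d$. Choose $\gamma\in G_F$ with $\chi(\gamma)$ of infinite order. Then the spectral sequence degenerates, and $\bH$ is the sum of the eigenspaces $\bH_{(i)}$, $0\leq i<d$, on which $\gamma$ acts by $\chi(\gamma)^{-i}$.

Let $h$ be the hyperplane class over $F$ and let $\bar h\in\bH$ be its image. We have $\bar h^d=0$, and $\bH_{(i)}=\bH^*_G(\B_j)\bar h^i\simeq\bH^*_G(\B_j)(-i)$ for $i\leq j$. The classes $h^d$ and $c_i$ vanish over $\bar F$. By the Hochschild--Serre spectral sequence they define classes $\{h^d\}$ and $\{c_i\}$ in $H^1(\Pi,-)$. The projective bundle relation on $\mathbb P(V)$ gives
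$$\bar h^{j+1}\{h^d\}+\sum_{i<n}\bar h^i\{c_{n-i}\}=0\quad\textrm{in }H^1(\Pi,\bH(n)).$$
The $\Pi$-module $\bH'=\bigoplus_{i\leq j}\bH_{(i)}$ injects into $\bH/\bar h^{j+1}\bH$. The cokernel twisted by $n$ has no $\gamma$-invariants, so this injection remains injective on $H^1(\Pi,-(n))$. Therefore $\{c_{n-j}\}=0$ in $H^1(\Pi,\bH^*_G(\B_j)(n-j))$. The subgroup $\G$ acts trivially on these coefficients, and evaluating at $\sigma$ gives the result.
\end{proof}

For $n\geq2$, each $x_n(\sigma)$ thus lifts to a class $\tilde x_n(\sigma)\in\bH^*(G,\B)$. For two such classes we have $\tilde x\,x'=\tilde x\,\tilde x'=x\,\tilde x'$. So a product containing at least two factors $x_n(\sigma)$ has a \emph{canonical lift} to $\bH^*(G,\B)$, obtained by lifting any one of them in any way. It is multilinear and alternating in these factors.

\subsection{Borel's classes}\label{sect-Borel}

Let $\cL_v$ be the set of lattices in $V\otimes F_v$, and let $\cL=\prod'_{v\nmid p}\cL_v$ be the set of lattices in $V$ which are standard at $p$. Let $\mathcal H$ be the space of hermitian metrics on $V\otimes\br$ modulo $\br_{>0}$. The orbifold
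$$Y_n=G\backslash(\mathcal H\times\cL)$$
is oriented of dimension $d_n=rn^2-1$. By \cite{BS}, $H_*(G,\B;R[\cL])$ is the homology of its Borel--Serre compactification relative to the boundary. The orders of the isotropy groups are bounded in terms of $F$ and $n$. Hence $\bH_*(G,\B;R[\cL])$ vanishes above degree $d_n$ and contains a fundamental class $[Y_n]$. The same holds for any sequence of finite covers of $Y_n$.

Let $\mathcal K_i=H^1(\X,\bq(i))$. It has dimension $r-1$ for $i=1$ and dimension $r$ for $i\geq2$. Projection to the indecomposables of stable homology, followed by the Chern class $c_i:K_{2i-1}(\co_F)_\bq\simeq\mathcal K_i$, defines a class $x_i\in H^{2i-1}(Y_n,\mathcal K_i)$. An element $\sigma\in G_{F_\infty}$ is a linear form on $\mathcal K_i\otimes\bq_p$, and these forms span the dual space. By the additivity in Lemma \ref{chern}, the form $\sigma$ takes $x_i$ to $x_i(\sigma)$. It follows from Lemma \ref{boundary} that $x_n$ vanishes on the boundary, so that canonical lifts exist over $\bq$. Evaluating products of the $x_i$ on $[Y_n]$, we obtain
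$$Z_n\in{\bigwedge}^{r-1}\mathcal K_1\otimes{\bigwedge}^r\mathcal K_2\otimes\cdots\otimes{\bigwedge}^r\mathcal K_n.$$

\begin{prop}\label{borel}
The elements $Z_n$ are nonzero. Define $z_n\in\bigwedge^r\mathcal K_n$ for $n\geq2$ by $Z_n=Z_{n-1}\otimes z_n$. There is $C_n\in\br^\times$, depending only on $n$, such that the Beilinson regulator of $z_n$ is $\pm C_n^r\,\zeta_F^*(1-n)$.
\end{prop}
\begin{proof}
This is Borel's argument \cite{Bo77}, with a noncompact quotient. The regulator at a complex place takes $x_i$ to a nonzero universal multiple of the invariant form $\mathrm{tr}(h^{-1}dh)^{2i-1}$, where $h$ is the metric at that place \cite{Bu}. For $i=1$ we use differences of two such forms. The product of all these forms is an invariant volume form on $\mathcal H$.

We claim that its integral over $Y_n$ is the value of its canonical lift on $[Y_n]$. A finite cover of each component of $Y_n$ is the product of a compact torus and an arithmetic quotient $Y$ for $SL_n$, and it suffices to treat $Y$, with $n\geq2$. Write the volume form of $Y$ as $\beta\wedge\beta'$, where $\beta$ is one of the factors of degree $2n-1$. For large finite $q$, the $L^q$-cohomology of $Y$ is the cohomology of its reductive Borel--Serre compactification \cite[Theorem 1]{Zu}. The boundary of the latter has codimension $2r(n-1)+1>2n-1$. Hence $\beta'=\beta'_c+d\gamma$, with $\beta'_c$ closed of compact support and $\gamma\in L^q\subset L^1$. Let $\beta_c$ be a compactly supported form cohomologous to $\beta$. Since $\beta$ is bounded, Stokes' theorem for integrable forms on a complete manifold \cite{Ga} gives
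$$\int\beta\wedge\beta'=\int\beta\wedge\beta'_c=\int\beta_c\wedge\beta'_c=\int\beta_c\wedge\beta',$$
which proves the claim.

The Tamagawa number of $GL_n$ is $1$ \cite{Weil}. The integral over $Y_n$ is therefore
$$\pm A_r\,B_n^r\,|D_F|^{n^2/2}\,\zeta_F^*(1)\,\zeta_F(2)\cdots\zeta_F(n),$$
where $A_r\neq0$ depends only on $r$ and $B_n\neq0$ only on $n$. We divide by the same expression for $n-1$ and apply the functional equation.
\end{proof}

\subsection{Derived classes}\label{sect-derived}

Let $v$ be an auxiliary prime with residue field $k_v$. An \emph{edge} is a pair of lattices $E\supset E'$ in $\cL_v$ with $E/E'\simeq k_v$. Let $\mathcal A_v$ be the set of edges, and consider the complex
$$\V_v=\left[R[\cL_v]\xrightarrow{t_1-t_2}R[\mathcal A_v]\right]$$
in cohomological degrees $0,1$. Here $t_1$ (resp. $t_2$) sends a lattice to the sum of the edges of which it is the larger (resp. smaller) member. We work in the derived category of smooth representations of $GL_n(F_v)$. The map $E\mapsto1_E$ defines a morphism $\iota_v:\V_v\to\cS(F_v^n)$.

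Let $a:k_v^\times\to R$ be the restriction of $\pm x_1(\varphi_v)$ to the units; the sign will be fixed in the proof of Proposition \ref{KS}. We view $a$ as a character of the stabilizer $K_{E,E'}$ of an edge, through its action on $E/E'$. The class $a\cdot1_E\in H^1(K_{E,E'},\cS(F_v^n))$ is a morphism $R[\mathcal A_v][-1]\to\cS(F_v^n)$.

We will transfer classes from the stabilizer of a line or hyperplane to $GL_n(k_v)$, and then restrict them to the diagonal torus. In the double coset formula only the $n$ fixed points of the torus contribute. Indeed, the stabilizer of any other point is a direct factor of the torus of index divisible by $p^k$, so its transfer map vanishes. In particular the transfer of $a$ is $a\circ\det$.

\begin{lem}\label{Dv}
The morphism $a\cdot1_E$ extends to a morphism $D_v:\V_v\to\cS(F_v^n)$.
\end{lem}
\begin{proof}
We must show that its composites with $t_1$ and $t_2$ agree. They are the transfers of $a\cdot1_E$ to $GL(E)$ and to $GL(E')$. The first is $(a\circ\det)\cdot1_E$. Identify $E/E'$ with $k_v$. Up to sign, $a\cdot1_{E-E'}$ is the coboundary of the function on $E-E'$ given by $x\mapsto a(x\bmod E')$. So the second transfer is that of $a\cdot1_{E'}$, namely $(a\circ\det)\cdot1_{E'}$.
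\end{proof}

We fix such a $D_v$ for each $n$ and each $v$. For $n=1$ we have $\V_v\simeq R[-1]$. The cohomology of $\cS(F_v^\times)$ is free of rank one and concentrated in degree $1$, where it is generated by the coboundary of $1_{\co_v}$. Hence
\begin{equation}\label{rankone}
H^0(F_v^\times,\cS(F_v))=0,\qquad\ev:H^i(F_v^\times,\cS(F_v))\simeq H^i(F_v^\times,R)\quad\textrm{for }i\geq1.
\end{equation}
Under this isomorphism $\iota_v$ is the valuation, up to sign. For $n=1$ we normalize $D_v$ so that it corresponds to $\pm x_1(\varphi_v)$.

Let $\V_S$ be obtained from $R[\cL]=\bigotimes'R[\cL_v]$ by replacing $R[\cL_v]$ with $\V_v$ for $v\in S$. Its terms compute the homology of finite covers of $Y_n$. Both $t_1$ and $t_2$ send $[Y_n]$ to the fundamental class of the cover. As there is no homology above degree $d_n$, the class $[Y_n]$ has a unique lift
$$\mu_S\in\bH_{d_n}(G,\B;\V_S).$$
The maps $\ev\circ D_v$ for $v\in S$, and the augmentations at the other primes, define a morphism $\ev D:\V_S\to R$.

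Let $n\geq2$. By Proposition \ref{borel} we can choose elements of $G_{F_\infty}$ on which $Z_{n-1}$ takes a nonzero value. We denote by $\omega\in\bH^{d_{n-1}}(G)$ the corresponding product of classes $x_i(\sigma)$, $i<n$, and by $Z_{n-1}(\omega)\in\bq_p^\times$ this value. For $\sigma\in\G^r$ we define, using the canonical lift,
$$K_S(\sigma)=\langle\omega\,x_n(\sigma_1)\cdots x_n(\sigma_r),\ \ev D(\mu_S)\rangle\in\bq_p.$$

\begin{prop}\label{KS}
The $K_S$ form a Kolyvagin system with values in $\bq_p$, on which $\Lambda$ acts by the weight $n$. We have $K_\emptyset=Z_{n-1}(\omega)\,z_n$.
\end{prop}
\begin{proof}
The morphism $\ev D$ factors through the permutation module on the lattices over $\co_F[1/pS]$. Lemma \ref{chern}(2) then shows that $K_S$ extends to a $\Lambda$-linear form on $\fX_S$ in each variable. The last assertion holds by definition. For the Kolyvagin relation it suffices to prove that, up to a negligible class,
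\begin{equation}\label{fs}
x_n(\tau_v)\cup(\ev\circ D_v)=x_n(\varphi_v)\cup(\ev\circ\iota_v)\quad\textrm{in }\Ext_G^{2n-1}(\V_v,R).
\end{equation}

On the stabilizer of a lattice $E\in\cL_v$, the class $c_n$ extends over the strict henselization of $\co_v$. This trivializes $x_n(\tau_v)$. On the stabilizer of an edge, the two trivializations differ by a class $\delta$ of degree $2n-2$. By purity, $\delta$ corresponds to the class $c_n(E)-c_n(E')$ with support in the closed point. We compute it on the classifying stack of the parahoric group scheme of the edge. The cohomology of its special fiber is that of the Levi subgroup, so we may assume $E=E_0\oplus L$ and $E'=E_0\oplus\pi L$, with $L$ of rank one and $\pi$ a uniformizer. The Whitney formula gives
$$\delta=\pm u_{n-1}(E'/\pi E),$$
with a sign independent of $n$ and $v$.

The cup product with $x_n(\tau_v)$ is thus null on both terms of $\V_v$. We choose these null-homotopies compatible with $t_1$; their defect of compatibility with $t_2$ is $\delta$. So this cup product is the composite
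$$\V_v\to R[\cL_v]\xrightarrow{t_2}R[\mathcal A_v]\xrightarrow{\pm\delta}R[\mathcal A_v][2n-2]\to\V_v[2n-1].$$
Both sides of (\ref{fs}) therefore come from classes on $GL_n(k_v)$. These are the transfer of $\pm a\cup\delta$, and the class $x_n(\varphi_v)$ of $k_v^n$. The $p$-part of the index of the diagonal torus is bounded in terms of $n$, so we may compare them on this torus. Let $a_i$ and $u_{1,i}$ be the classes $a$ and $u_1$ of its $i$-th factor. Both classes restrict to $\pm\sum_ia_i\prod_{j\neq i}u_{1,j}$, the first by the double coset formula and the second by the Whitney formula. The signs do not depend on $n$ or $v$, and we choose the sign of $a$ so that they agree.
\end{proof}

\section{The Eisenstein class}\label{sect-Eis}

In this section $\ell$ is a supersingular prime. The field $F$ splits the quaternion algebra $B$ over $\bq$ ramified at $\ell$ and $\infty$, so it embeds in $M_r(B)$. Hence $\co_F$ acts on an abelian variety $A/\bar{\mathbb F}_\ell$ isogenous to the $r$-th power of a supersingular elliptic curve. The Tate module of $A$ prime to $\ell$ is free of rank one over $\hat\co_F^\ell$, and we fix a basis. The formal group of $A$ is a product of one-dimensional formal $\co_{\lambda_j}$-modules $\mathcal F_j$, on which a uniformizer has degree $\ell^2$. We also fix a trivialization of $R(1)$ over $\bar{\mathbb F}_\ell$.

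\subsection{Construction}

Let $\tilde A$ be the limit of $A^n$ under multiplication by all positive integers. We set $V^\ell=V\otimes\ba_f^\ell\subset\tilde A(\bar{\mathbb F}_\ell)$ and $\cS=\cS(V^\ell)$. The discrete group $V^\ell\rtimes GL_n(F)$ acts on $\tilde A$. We have $R\Gamma(\tilde A,R)=R$, and by purity
$$\varinjlim_CR\Gamma_C(\tilde A,R)=\cS[-2rn],$$
where $C$ runs over the compact open subsets of $V^\ell$. This identification is equivariant, because the inseparable degrees which occur are powers of $\ell^2=1\in R$. Forgetting supports gives an equivariant morphism $\mathrm{cl}:\cS\to R[2rn]$. It has two partial trivializations.

First, $R\Gamma(\tilde A,R)$ can be computed by restriction to the origin. So $\mathrm{cl}$ is null on $\cS_0=\ker(\ev)$, equivariantly for $GL_n(F)$. It factors as $e\circ\ev$, where
$$e\in H^{2rn}(GL_n(F),R)$$
is the equivariant Euler class of the local scheme of $\tilde A$ at the origin.

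Second, let $V_t=V\otimes F_t$, and let $\cS^0\subset\cS$ be the kernel of integration over $V_t$. The group $V_t$ is a union of profinite groups of order prime to $p$, so $H_*(V_t,\cS^0)=0$. Thus
\begin{equation}\label{vanish}
R\Hom_{V_t}(\cS^0,Y)=0\quad\textrm{for every trivial $V_t$-module }Y.
\end{equation}
Hence $\mathrm{cl}$ is null on $\cS^0$ in a unique way, equivariantly for $V_t\rtimes GL_n(F)$.

\begin{defn}
Let $\cS^{00}=\cS^0\cap\cS_0$. The Eisenstein class
$$\Eis_n\in\Ext^{2rn-1}_{GL_n(F)}(\cS^{00},R)$$
is the difference of these two null-homotopies. Its coboundary for the exact sequence $0\to\cS^{00}\to\cS^0\xrightarrow{\ev}R\to0$ is $e$.
\end{defn}

Choose $\pi_j\in\mathfrak o^\times$ to be a uniformizer at $\lambda_j$ and congruent to $1$ modulo $\lambda_i$ for $i\neq j$. Let $G_\ell=GL_n(\co_F\otimes\bz_{(\ell)})\times\prod_j\pi_j^\bz$, and let $\alpha_j\in H^1(G_\ell)$ be dual to $\pi_j$.

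\begin{lem}\label{euler}
There is $\beta\in R^\times$, independent of $n$, such that
$$e=\pm\beta^n\,x_n(\varphi_{\lambda_1})\cdots x_n(\varphi_{\lambda_r})\,\alpha_1\cdots\alpha_r\quad\textrm{in }\bH^{2rn}(G_\ell).$$
\end{lem}
\begin{proof}
Let $q=\ell^2$. Choose a coordinate $X$ on $\mathcal F_j$ in which $\pi_j$ acts by a power series in $X^q$ with leading term $X^q$. By purity, $e$ can be computed on the completed local ring $\bar{\mathbb F}_\ell[[X_{ij}]]$ of $A^n$, where $i\leq n$ and $j\leq r$. We may pass to perfections throughout, so that the $\pi_j$ act invertibly.

Conjugating by $X_{ij}\mapsto s_jX_{ij}$, we get an action on $\bar{\mathbb F}_\ell[s_1,\dots,s_r][[X_{ij}]]$. Here $\pi_j$ raises $s_j$ to the $q$-th power and fixes the other $s_i$. The closed subscheme $X=0$ is an affine space, so its equivariant Euler class is constant. At the fixed point $s=(1,\dots,1)$ this class is $e$. At $s=0$ we find the completion of $\prod_j\ba^n$, where $GL_n(k_{\lambda_j})$ acts linearly on the $j$-th factor and $\pi_j$ is the Frobenius morphism of that factor.

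On the \'etale site, the Frobenius morphism is inverse to the arithmetic Frobenius. The Euler class of the $j$-th factor is therefore the top Chern class of $k_{\lambda_j}^n$ over $k_{\lambda_j}$, namely $\beta_j^n(u_n-x_n(\varphi_{\lambda_j})\alpha_j)$. The unit $\beta_j$ compares the two trivializations of $R(1)$. We take the product over $j$ and recall that $u_n$ is negligible.
\end{proof}

For $\lambda=\lambda_j$ we consider the complex $\V_\lambda=[R[\cL_\lambda]\xrightarrow{1-\pi_j}R[\cL_\lambda]]$ in degrees $0,1$. The augmentations of its two terms are morphisms $\iota_\lambda:\V_\lambda\to R$ and $D_\lambda:\V_\lambda\to R[-1]$. We have $\bigotimes_\lambda\V_\lambda\simeq\mathcal Z[-r]$, where $\mathcal Z=R[G/G\cap G_\ell]$. Under Shapiro's lemma, $\bigotimes\iota_\lambda$ corresponds to $\pm\alpha_1\cdots\alpha_r$. Let $\V_{S,\ell}$ be obtained from $\V_S$ by replacing each $R[\cL_\lambda]$ with $\V_\lambda$. As before, $[Y_n]$ has a unique lift $\mu_{S,\ell}\in\bH_{d_n}(G,\B;\V_{S,\ell})$.

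\subsection{The elements $\Theta^\ell_S$}

Here $n=1$. By Shapiro's lemma we may replace $G$ with $F^\times$, provided we add the factors $R[\cL_\fp]$, $\fp\mid p$, to $\V_{S,\ell}$. Let the finite id\`eles act on $\cS\otimes\Lambda_k$ by
$$(y*\phi)(x)=\psi(y)\,\phi(y^{-1}x).$$
This is the usual action on $F^\times$, and on $F_v^\times$ for $v\in S$ or $v\mid\ell$. At these primes we use the morphisms $D_v$. At the other primes we use the equivariant map on $R[\cL_v]$ which sends $\co_v$ to
$$\psi\cdot1_{\co_v^\times}\ \textrm{ if }v\mid p,\qquad1_{\co_t}-\N t^{-1}1_{t^{-1}\co_t}\ \textrm{ if }v=t,\qquad1_{\co_v}\ \textrm{ otherwise}.$$
The tensor product is a morphism $D^\psi:\V_{S,\ell}\to\cS^{00}\otimes\Lambda_k[-r]$, and we set
$$\Theta^\ell_S=\langle\Eis_1,\ D^\psi(\mu_{S,\ell})\rangle\in\Lambda[1/p].$$

\begin{prop}\label{theta}
\begin{enumerate}
\item $\Theta^\ell_S$ belongs to $\bz_p[[\chi(G_F)]]\subseteq\Lambda$.
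\item For $\co$ and $m$ as in Section \ref{sect-rigid}, we have $\Theta^\ell_S\in\varpi^m\co$.
\item With the notation of Lemma \ref{alglead}, there is $u'\in\bz_p^\times$ such that
$$\Theta^\ell_S\equiv u'\,\theta(1)\,\frac{|Cl_S|}{w}\,\Reg_S(\varphi_\ell)\pmod{T^g\bq_p[[T]]}.$$
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\co_p=\co_F\otimes\bz_p$. The function $\psi\cdot1_{\co_p^\times}$ is the sum of the $y*1_{1+p^k\co_p}$ for $y\in(\co_p/p^k)^\times$. We may therefore compute $\Theta^\ell_S$ on the cover of $Y_1$ of level $p^k$, with the function $1_{1+p^k\co_p}$. For $p^k\geq3$ this cover is a closed manifold. Its fundamental class and the lift thereof exist with coefficients in $R$, without denominators.

(2) and (3). Replace also $R[\cL_\fp]$, for $\fp\mid p$, with the complex $[R[\cL_\fp]\xrightarrow{1-\pi}R[\cL_\fp]]\simeq R[-1]$, where $\pi$ is a uniformizer. The class $\mu_{S,\ell}$ lifts uniquely to a class $\mu$, which is the fundamental class of an iterated mapping torus of $Y_1$. The local morphism at $\fp$ becomes, up to sign, the class of the cocycle
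$$\zeta_\fp(y)=\psi\cdot(1_{y\co_\fp}-1_{\co_\fp})\in\cS(F_\fp^\times)\otimes\Lambda_k,\qquad y\in F_\fp^\times.$$
For $\fp\neq\fp_0$ we subtract from $\zeta_\fp$ the coboundary of $1_{\co_\fp}$. This is allowed because the factor at $\fp_0$ keeps the product inside $\cS^{00}$. The new cocycle takes values in $\cS(F_\fp)\otimes J_\fp$, and its value at $0$ is $1-\psi(y)$. In particular $\Theta^\ell_S\in\mathfrak b[1/p]$.

Modulo $\mathfrak a$, the cocycle $\zeta_{\fp_0}$ is the class of the extension $0\to\cS(F_{\fp_0}^\times)\to\cS(F_{\fp_0})\to R\to0$. The tensor product of this extension with the other local factors maps to $0\to\cS^{00}\to\cS^0\to R\to0$. The coboundary of $\Eis_1$ is $e$, so modulo $\mathfrak{ab}[1/p]$ we obtain
$$\Theta^\ell_S\equiv\pm(1-\N t^{-1})\Big\langle\psi\cdot e\prod_{v\in S}x_1(\varphi_v)\prod_{\fp\neq\fp_0}(\psi|_{F_\fp^\times}-1),\ \mu\Big\rangle,$$
where the first factor $\psi$ is a function on the set of connected components. We insert Lemma \ref{euler}. The classes $\alpha_j$ undo the mapping tori at the $\lambda_j$. What remains is one copy of the classifying orbifold of $\co_F[1/pS]^\times$ for each element of $Cl_S$. Hence
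\begin{equation}\label{lead}
\Theta^\ell_S\equiv\pm\beta\,\frac{\theta(1)}{w}\sum_{\mathfrak c\in Cl_S}\psi(\mathfrak c)\,\Reg_S(\varphi_\ell)\pmod{\mathfrak{ab}[1/p]},
\end{equation}
which gives (3).

For (2) we may assume $\varpi\nmid p$. If $J_\fp\co=\co$ for some $\fp$, we take $\fp_0=\fp$, and then $\mathfrak b\co=\varpi^m\co$. Otherwise $\mathfrak b\co=\varpi^{g-1}\co$, which suffices unless $J\co=\co$. In the last case $m=g$. The right hand side of (\ref{lead}) is killed by $J$, so $\Theta^\ell_S\in\mathfrak{ab}\co=\varpi^g\co$.
\end{proof}

\subsection{Constant terms}

Now let $n\geq2$. Let $V'\subset V$ be a standard line or hyperplane and let $V''=V/V'$. We denote their dimensions by $n'$ and $n''$. Let $P=M\ltimes U$ be the stabilizer of $V'$ in $G$, and let $\B_P$ be the link of $V'$ in $\B$.

Let $X$ be a complex of smooth representations of the corresponding adelic parabolic subgroup away from $p$. Its unipotent radical is a union of profinite groups of order prime to $p$, in which $U$ is dense. Hence $X\mapsto X_U$ is exact and $C_*(U,X)\simeq X_U\otimes C_*(U,R)$. The top homology $\mathrm{or}=H_{2rn'n''}(U,R)$ is free on the class of the standard lattice. We get natural Gysin maps, and dually integration maps for any $M$-module $Y$:
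\begin{align*}
H_i(M,\B_P;X_U\otimes\mathrm{or})&\longrightarrow H_{i+2rn'n''}(P,\B_P;X),\\
\textstyle\int_U:\Ext^{i+2rn'n''}_P(X,Y)&\longrightarrow\Ext^i_M(X_U\otimes\mathrm{or},Y).
\end{align*}

We take $X=\mathcal Z\otimes\cS^0(V^{p\ell})$, where $V^{p\ell}=V\otimes\ba_f^{p\ell}$. It maps to $\cS^0$ by the augmentation of $\mathcal Z$ and the function $1_{\co_p^n}$. Let $X_0$ be the kernel of $\ev:X\to\mathcal Z$.

\begin{lem}\label{constant}
There is $\Omega\in R^\times$, independent of $n$, with the following property. Let $\eta\in\Ext^{2rn-1}_P(X,R)$ restrict to $\Eis_n$ on $X_0$. If $n''\geq2$ then $\int_U\eta$ is negligible. If $n''=1$ then, up to a negligible class, $\int_U\eta$ is the pull-back of $\Eis_1$ under
$$\phi\longmapsto\Big(x\mapsto(\Omega\,\N(x_p))^{n-1}\,1_{\co_p}(x_p)\int_{V'^{\,p\ell}}\phi(x',x^p)\,dx'\Big).$$
\end{lem}

The function on the right belongs to $\cS^{00}$, since $\N(x_p)^{n-1}$ vanishes in $R$ near $x_p=0$.

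\begin{proof}
Let $X_1\subset X_0$ be given by the functions which vanish on $V'^{\,p\ell}$. Consider the central element of $M$ acting by $1$ on $V'$ and by $1+p$ on $V''$. It acts trivially on $(X/X_1)_U$, and by a nonzero power of $1+p$ on $\mathrm{or}$. So $\Ext^*_M((X/X_1)_U\otimes\mathrm{or},R)$ is negligible, and it suffices to prove the formulas on $X_1$, where $\eta=\Eis_n$.

Write $\tilde A=\tilde A'\times\tilde A''$. Since $\tilde A'$ is acyclic, enlarging a support to the inverse image of its projection gives a $V_t\rtimes P$-equivariant morphism
$$\mathrm{cl}':\cS(V^\ell)\to\cS(V''^{\,\ell})[2rn'],$$
whose composite with $\mathrm{cl}$ for $V''$ is $\mathrm{cl}$ for $V$. It takes the functions vanishing on $V'^{\,\ell}$ to $\cS_0(V''^{\,\ell})$, compatibly with the null-homotopies at the origin. By (\ref{vanish}), it lifts uniquely to a morphism between the modules $\cS^0$, compatibly with the second null-homotopies. Now $\cS^{00}$ is the homotopy fiber product of $\cS^0$ and $\cS_0$ over $\cS$. We obtain a morphism $\mathrm{cl}':X_1\to\cS^{00}(V''^{\,\ell})[2rn']$ such that $\Eis_n=\Eis_{n''}\circ\mathrm{cl}'$.

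The class $\int_U\mathrm{cl}'$ has degree $2rn'(1-n'')$, so it vanishes if $n''\geq2$. If $n''=1$ it is a map of modules, which we compute at a point $x\in\ba_f^\ell$ with $x_p\in\co_p$. The fiber over $x$ is $\tilde A'$, on which $u\in U$ acts by translation by $ux$. The restriction of $\phi$ to this fiber is the pull-back of a zero-cycle on an abelian variety related to $A^{n-1}$ by isogenies of degree prime to $p$. The class of this cycle is $\int\phi(x',x^p)dx'$ times the class of a point in
$$H^{2r(n-1)}(A^{n-1},R)=\Hom\big({\textstyle\bigwedge}^{2r(n-1)}T_pA^{n-1},R\big).$$
A sufficiently small lattice in $U$, standard at $p$, acts on $\tilde A'$ by deck transformations of this covering, through $u\mapsto ux$. The value of the point class on the generator of $\mathrm{or}$ is therefore the determinant of $x_p:\co_p^{n-1}\to T_pA^{n-1}$. This is $(\Omega\,\N(x_p))^{n-1}$, where $\Omega$ compares the orientations of $\co_F$ and of $T_pA$.
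\end{proof}

We also need the constant term of $D_v$. Let $n''=1$ and $v\in S$, and denote by primes and double primes the objects attached to $V'$ and $V''$. The orbits of lattices under the unipotent radical are the pairs of lattices in $V'\otimes F_v$ and $V''\otimes F_v$. The orbits of edges are the pairs consisting of an edge and a lattice. The multiplicities in the differential are powers of $\N v=1\in R$. So $(\V_v)_U$ is the quotient of $\V_v'\otimes\V_v''$ by its term of degree $2$.

\begin{lem}\label{leibniz}
The composite of $D_v$ with integration over $V'\otimes F_v$ defines a morphism $\V_v'\otimes\V_v''\to\cS(F_v)$ of the form
$$(\ev\circ\iota_v')\otimes D_v''+B_v\otimes\iota_v''+B_v^-\otimes B_v^+,$$
where $B_v\in\Hom(\V_v',R)$, $B_v^-\in\Ext^{-1}(\V_v',R)$ and $B_v^+\in\Ext^1(\V_v'',\cS(F_v))$.
\end{lem}
\begin{proof}
By (\ref{rankone}), the modules $\Ext^i(\V_v'',\cS(F_v))$ are free and vanish for $i<0$, and $D_v''$, $\iota_v''$ form a basis for $i=0$. The modules $\Ext^i(\V_v',R)$ vanish for $i<-1$, and $\Ext^{-1}(\V_v',R)=R$. The K\"unneth formula gives a decomposition of the required shape, with some coefficient of $D_v''$. To find this coefficient we restrict to the subcomplex $\V_v'\otimes R[\mathcal A_v''][-1]$, on which $\iota_v''$ vanishes. There the morphism is $(\ev\circ\iota_v')\otimes(a\cdot1_{\co_v})$ by the definition of $D_v$, and $a\cdot1_{\co_v}$ is a basis of $H^1(\co_v^\times,\cS(F_v))$.
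\end{proof}

In the same way, $(\V_\lambda)_U$ receives a map from $\V_\lambda'\otimes\V_\lambda''$ which is the identity in degree $0$. Under this map $D_\lambda$ becomes $\iota_\lambda'\otimes D_\lambda''+D_\lambda'\otimes\iota_\lambda''$.

\subsection{The reciprocity law}

We pass to the limit in $\beta$ and $\Omega$, and set $u_\ell=\Omega^{-1}[\Omega/\beta]\in\Lambda^\times$.

\begin{thm}\label{reciprocity}
Let $n\geq2$. There are numbers $c_S\in\bq_p$, independent of $\ell$ and $t$, with $c_\emptyset=\pm Z_{n-1}(\omega)$, such that for every $S$ and every supersingular prime $\ell$ we have
$$\theta(n)\,\mathcal E(n)\,K_S(\varphi_\ell)=\sum_{S'\subseteq S}c_{S-S'}\cdot(u_\ell\,\Theta^\ell_{S'})(n).$$
\end{thm}
\begin{proof}
We work modulo negligible classes. The signs below come from orientation conventions and do not depend on $S$, $\ell$ or $t$. Let $D:\V_{S,\ell}\to X[-r]$ be given by $D_v$ for $v\in S$, by $E\mapsto1_E-\N t^{-n}1_{t^{-1}E}$ at $t$, and by $E\mapsto1_E$ at the other primes not dividing $p\ell$.

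\textbf{(1)} We first apply Stokes' formula. By Lemma \ref{euler}, the pull-back of $e$ to $\mathcal Z$ has a canonical lift $\tilde e$ relative to $\B$, and
$$\langle\omega\cup\ev^*\tilde e,\ D(\mu_{S,\ell})\rangle=\pm\beta^n\,\theta(n)\,K_S(\varphi_\ell).$$
Extend a cocycle representing $\Eis_n$ from $X_0$ to a cochain on $X$. Its coboundary is the pull-back of a cocycle representing $e$ on $\mathcal Z$. After changing the extension by a cochain on $\mathcal Z$, we may assume that this cocycle vanishes on $\B$ and represents $\tilde e$. The restriction of the cochain to $\B$ is then a cocycle $\eta$, equal to $\Eis_n$ on $X_0$. We get
$$\beta^n\,\theta(n)\,K_S(\varphi_\ell)=\pm\langle\omega\cup\eta,\ D(\partial\mu_{S,\ell})\rangle,$$
where $\partial\mu_{S,\ell}\in\bH^G_{d_n-1}(\B;\V_{S,\ell})$ is the boundary of $\mu_{S,\ell}$.

\textbf{(2)} We now localize on two faces. Let $\B^\circ\subset\B$ be the complement of the vertices given by lines and hyperplanes. For $n\geq3$ it is the union of two invariant open subsets. The first retracts onto $\B_1$, and the second onto the set of pairs consisting of a line inside a hyperplane. The classes $x_{n-1}(\sigma)$ vanish on the first by Lemma \ref{boundary}, and on the second by Lemma \ref{chern}(1). So the product of two such factors of $\omega$ lifts to
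$$\bH^*_G(\B,\B^\circ)=\bigoplus_P\bH^*(P,\B_P),$$
where $P$ runs over the two parabolic subgroups considered above. Since $r\geq3$, $\omega$ has a third factor $x_{n-1}(\sigma)$. It lifts to $\bH^*(M,\B_P)$ by Lemma \ref{boundary} in rank $n-1$. It follows that the $P$-component of the resulting lift of $\omega$ is the pull-back of the canonical lift $\omega_M\in\bH^*(M,\B_P)$. For $n=2$ there is only one $P$, both $\B^\circ$ and $\B_P$ are empty, and the same conclusion is immediate.

The face of $P$ is a torus bundle over $Y_{n'}\times Y_{n''}$. The image of $\partial\mu_{S,\ell}$ in $\bH_*(P,\B_P;\V_{S,\ell})$ is the Gysin image of $\pm\mu'_{S,\ell}\times\mu''_{S,\ell}$, because both are the unique lift of the fundamental class of this face. Here a pair of lattices $(E',E'')$ is endowed with the class in $\mathrm{or}$ of its fiber, which is the class of the lattice $\Hom(E'',E')$. By the projection formula,
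$$\beta^n\,\theta(n)\,K_S(\varphi_\ell)=\sum_P\pm\Big\langle\omega_M\cup\int_U\eta,\ D(\mu'_{S,\ell}\times\mu''_{S,\ell})\Big\rangle.$$
By Lemma \ref{constant}, only the term with $n''=1$ remains.

\textbf{(3)} We compute this term. If $E''=y\co_F$, the class of the fiber is $\mathrm{vol}(E')^{-1}|y|^{n-1}$ times the standard generator of $\mathrm{or}$. Integration over $V'$ multiplies by $\mathrm{vol}(E')$. At the primes outside $pS\ell$, including $t$, the map of Lemma \ref{constant} thus produces the local factors of $D^\psi$ in weight $n$, where $\psi$ becomes $\nu^{n-1}$. At $\fp\mid p$, with a uniformizer $\pi$, it produces
$$\N(x)^{n-1}1_{\co_\fp}=\sum_{j\geq0}\N\fp^{j(n-1)}\,\pi^j*(\nu^{n-1}1_{\co_\fp^\times}).$$
Since $\pi$ fixes $\mu''_{S,\ell}$, the primes above $p$ contribute the additional factor $\Omega^{n-1}\mathcal E(n)^{-1}$.

At the primes in $S$ and above $\ell$ we expand according to Lemma \ref{leibniz} and the formula following it. The cycle becomes a sum of products $y'\times y''$ of classes for $GL_{n-1}$ and $GL_1$, with $\deg y''\leq2r-1$. Equality holds exactly when no $B_v^+$ and no $\iota_\lambda''$ occurs. By Lemma \ref{chern}(1), $\omega_M$ is the sum of $\omega'\times1$ and of terms of positive degree on $GL_1$. The class $\Eis_1$ has degree $2r-1$, so only $\omega'\times1$ and the terms with $\deg y''=2r-1$ contribute. These terms are indexed by the set $S'\subseteq S$ of primes at which $D_v''$ is chosen. The term of $S'$ is $\Omega^{n-1}\mathcal E(n)^{-1}\Theta^\ell_{S'}(n)$ times
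$$c_{S-S'}:=\pm\Big\langle\omega',\ \Big(\bigotimes_{v\in S-S'}B_v\Big)(\mu'_{S-S'})\Big\rangle.$$
This number depends only on $S-S'$, and $c_\emptyset=\pm Z_{n-1}(\omega)$.
\end{proof}

\section{Zeta-values}

\subsection{The main conjecture}\label{sect-IMC}

\begin{prop}\label{Lambda}
There is a Kolyvagin system $\kappa$ with values in $\Lambda$ such that
$$\kappa_\emptyset(n)=\pm\theta(n)\,\mathcal E(n)\,z_n\ \ \textrm{for }n\geq2,\qquad\kappa_S(\varphi_\ell)=u_\ell\,\Theta^\ell_S\ \ \textrm{for all }S,\ell.$$
Moreover, for any $S$ and $\sigma\in\G^r$ there are $S^+\supset S$ and $\ell$ such that every Kolyvagin system takes the same value at $(S,\sigma)$ and at $(S^+,\varphi_\ell)$.
\end{prop}
\begin{proof}
We begin with the last assertion. By Lemma \ref{cheb}(1) there are new primes $v_j$ with $\varphi_{v_j}=\sigma_j$ in $\fX_S$. Let $S^+=S\cup\{v_1,\dots,v_r\}$. By Lemma \ref{cheb}(2) we can choose $\ell$ with $\varphi_{\lambda_j}=\tau_{v_j}$ in $\fX_{S^+}$. It remains to apply the Kolyvagin relation $r$ times.

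For $n\geq2$, since $c_\emptyset\neq0$, there are unique forms $\kappa^n_S$ with values in $\bq_p$ such that
$$\theta(n)\,\mathcal E(n)\,K_S=\sum_{S'\subseteq S}c_{S-S'}\,\kappa^n_{S'}.$$
Here forms on $\fX_{S'}$ are pulled back to $\fX_S$, and $\tau_v$ vanishes in $\fX_{S'}$ for $v\notin S'$. By Proposition \ref{KS} and induction on $|S|$, $\kappa^n$ is a Kolyvagin system. By Theorem \ref{reciprocity} and the same induction, $\kappa^n_S(\varphi_\ell)=(u_\ell\Theta^\ell_S)(n)$. So for each $\sigma\in\G^r$, the function $n\mapsto\kappa^n_S(\sigma)$ is given by the element $u_\ell\Theta^\ell_{S^+}$, which lies in $\Lambda$ by Proposition \ref{theta}(1). The result follows since $\G$ generates $\fX_S$ and the weights $n\geq2$ separate the elements of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IMC}]
Write $\kappa_\emptyset=fb_\emptyset=f\theta\epsilon$, with $f$ in the total fraction ring of $\Lambda$. The interpolation formula of Proposition \ref{Lambda} shows that $f$ does not depend on $t$. Let $\co$ be as in Section \ref{sect-rigid}, and choose $t$ with $\theta\co=I\co$. By Propositions \ref{Lambda} and \ref{theta}(2), $\kappa$ takes values in $\varpi^m\co$. Hence $f\in\co$ by Proposition \ref{rigid}. As $\co$ is arbitrary, $f$ belongs to the normalization of $\Lambda$. This proves the first assertion.

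Next let $\co$ be the localization at the weight one, so that $\varpi=T$ and $m=g-1$. Choose a minimal set $S$ and $\sigma\in\G^r$ such that $b_S(\sigma)$ is nonzero modulo $T^g$. Take $S^+$ and $\ell$ as in Proposition \ref{Lambda}. Proposition \ref{rigid} gives
$$u_\ell\,\Theta^\ell_{S^+}=\kappa_S(\sigma)\equiv f(1)\,b_S(\sigma)=f(1)\,b_{S^+}(\varphi_\ell)\pmod{T^g}.$$
Comparing Lemma \ref{alglead} with Proposition \ref{theta}(3), we find $f(1)\in\bz_p^\times$. So $f$ is a unit on the component containing the weight one.

Let $p=2$. There are two components. Their localizations at the prime $(2)$ have the same residue field $\mathbb F=\mathbb F_2((T))$ as $\Lambda$-algebras, and $m=0$ for both. They have the same minimal sets, since these are defined in terms of the spaces $\fX_S\otimes\mathbb F$. Over the localization of $\Lambda$ at the kernel of $\Lambda\to\mathbb F$, the complex $C_S$ has amplitude $[1,2]$, so $b_S$ takes values in this localization. So does $\kappa_S$. Their reductions to $\mathbb F$ are therefore the same for the two components. By Proposition \ref{rigid}, the two components of $f$ are congruent modulo $2$ in $\bz_2[[T]]$. One of them is a unit, hence so is the other.

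Let $p$ be odd and $\mu_p\subset F$. Then $C$, $\theta$ and the $\Theta^\ell_S$ are defined over $\Lambda'=\bz_p[[1+p\bz_p]]$, and we may assume that $\epsilon$ is as well. Evaluate $\kappa_\emptyset=f\theta\epsilon$ at some $\sigma\in\G^r$ with $\epsilon(\sigma)\neq0$. We find that $u_\ell^{-1}f$ lies in the fraction field of $\Lambda'$ for some $\ell$. Since $\Lambda'$ maps isomorphically onto each component, $f$ is a unit on all of them.
\end{proof}

\subsection{Proof of the special value formula}\label{sect-end}

\begin{proof}[Proof of Theorem \ref{divisibility}]
Let $F$ be totally imaginary with $r\geq3$, and let $\xi$ be a generator of $\bigwedge^r(H^1(\X,\bz(n))/\mathrm{tors})$. By Proposition \ref{borel} and (\ref{rho}),
$$z_n=\pm C_n^r\,\rho(F,n)\,\frac{h_n}{w_n}\,\xi.$$
For every $r$ there is a totally imaginary abelian field of degree $2r$, and for such a field $\rho=1$. Hence $C_n^r$ is rational for all $r\geq3$, and so is $C_n$. For any prime $p$, the element $\epsilon(n)$ is a $p$-adic unit times $(h_n/w_n)\xi$, and $\mathcal E(n)$ is a $p$-adic unit. Theorem \ref{IMC} therefore gives
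$$\mathrm{ord}_p\big(C_n^r\,\rho(F,n)\big)=\mathrm{ord}_p\,f(n)\geq0,$$
with equality if $\mu_p\subset F$. Applying this to $F=\bq(\mu_{7p})$, we find $\mathrm{ord}_p\,C_n=0$. Thus
\begin{equation}\label{ineq}
\mathrm{ord}_p\,\rho(F,n)\geq0,\quad\textrm{with equality if }\mu_p\subset F.
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As recalled in the introduction, it suffices to show that $\delta(F)=\mathrm{ord}_p\,\rho(F,n)$ vanishes for $n\geq2$ and $\mu_p\subset F$. The defect of the Tamagawa number conjecture depends only on the motive and is multiplicative in direct sums, also at the prime $2$ \cite{BF}. So $\delta$ extends to a $\bq$-linear form on the span of the permutation characters $\mathrm{Ind}_F^\bq1$ of $G_\bq$.

Let $F$ be totally imaginary with $\mu_p\subset F$. If $L/F$ is biquadratic with intermediate fields $L_1,L_2,L_3$, then
$$2\delta(F)=\delta(L_1)+\delta(L_2)+\delta(L_3)-\delta(L).$$
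Applying this twice, we may assume $[F:\bq]\geq6$, and then $\delta(F)=0$ by (\ref{ineq}). This settles the case of odd $p$.

Now let $p=2$, and let $F$ have $r_1$ real places. The virtual character $\phi=\mathrm{Ind}_F^\bq1-r_1\cdot1$ vanishes on complex conjugations. As $\delta(\bq)=0$, we must show that $\delta(\phi)=0$. Let $\Gamma$ be the Galois group of a totally imaginary Galois number field containing $F$. By the theorem of Artin--Schreier, a complex conjugation $c$ generates its centralizer in $G_\bq$. By compactness, there is a finite quotient $\Gamma'$ of $G_\bq$ above $\Gamma$ such that the centralizer of $c$ in $\Gamma'$ maps onto $\langle c\rangle\subset\Gamma$.

By Artin's induction theorem, $\phi$ is a rational combination of the characters $\mathrm{Ind}_H^{\Gamma'}(\phi|_H)$ with $H\subset\Gamma'$ cyclic. If $H$ contains no complex conjugation, then $\phi|_H$ is a rational combination of permutation characters of subgroups with the same property. If $H$ contains a complex conjugation, then its image in $\Gamma$ has order two. In that case $\phi|_H$ is a multiple of $\mathrm{Ind}_{H_0}^H1$, where $H_0=\ker(H\to\Gamma)$ contains no complex conjugation. So $\phi$ is a rational combination of the permutation characters of totally imaginary fields, and $\delta(\phi)=0$.
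\end{proof}

\begin{rem}
If $p$ is odd and $\mu_p\not\subset F$, we have not shown that $f$ is a unit on every component of $\Lambda$. The components are disjoint, so the congruence used for $p=2$ has no analogue. It would be interesting to know whether the elements $\Theta^\ell_S$ satisfy the Artin formalism for $F(\mu_p)/F$.
\end{rem}

\end{document}
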